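\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\D}{\mathsf D}
\newcommand{\uu}{\mathsf u}
\newcommand{\nn}{\mathsf n}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}

\title[Energy exchange in dispersing billiards]{A derivation of the energy exchange between weakly interacting particles in dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We consider any finite number of particles that move in planar Sinai billiards with finite horizon and interact through weak smooth pair potentials. We prove that in the weak coupling limit their energies converge to a diffusion with Green--Kubo coefficients. As a consequence, for three or more particles the ergodic hypothesis holds in the limit of vanishing interaction.
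\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Statistical mechanics takes for granted that an arbitrarily weak interaction makes the parts of a mechanical system share their energy. Equipartition rests on this assumption, and so does the theory of heat conduction \cite{BLR}. To deduce it from Newton's equations one needs a source of randomness in the motion of the individual parts. Dispersing billiards are the standard mechanical model with this property.

For a single particle in a planar dispersing billiard there is a detailed theory \cite{CM}, which includes exponential mixing of the flow \cite{BDL}. It has led to proofs of diffusion \cite{BS}, of the existence of viscosity \cite{BSp}, and of Ohm's law \cite{CELS}. Much less is known for several particles. Ergodicity has been proved for hard core interactions \cite{BLPS,Si}, but without information on time scales. For smooth interactions it can fail \cite{Don}.

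Gaspard and Gilbert \cite{GG} proposed to approach heat conduction in two steps. The first is to derive a Markov process for the energies of weakly interacting billiard particles, and the second is to study that process on large lattices. Dolgopyat and Liverani \cite{DL} carried out the first step for a weak smooth coupling, with the billiards replaced by geodesic flows on negatively curved manifolds of dimension at least three. Liverani and Olla \cite{LO} treated oscillators with an added noise. For billiards, the papers \cite{BGNST,BNST} identify the expected limit in a model with rare collisions and provide equidistribution estimates for one particle. Particles coupled through a thermostat were analyzed heuristically in \cite{BCKL1}, and rigorously in \cite{BCKL2} after replacing the scatterers by random collisions. The recent survey \cite[Section~8]{DeL} lists billiards with more than one particle among its open problems.

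Here we prove the weak coupling limit for planar dispersing billiards. The dynamics is Hamiltonian, and only the initial condition is random. The particles may share one table, which gives a gas in a periodic array of scatterers, or occupy the cells of a finite lattice. The result reads as follows; the full statements are Theorem~\ref{thm_main} and Theorem~\ref{thm_ergodic}.

\begin{theorem}[Energy exchange]
  \label{thm_intro}
  Let $N$ particles move in dispersing billiards on the two-dimensional torus with finite horizon, and let them interact through smooth pair potentials $\eps V_{ij}$. Fix an absolutely continuous initial distribution. As $\eps\to0$, the kinetic energies $E_i(\eps^{-2}t)$ converge in distribution to the diffusion with generator
  \begin{equation*}
    \sum_{i<j}(\partial_{E_i}-\partial_{E_j})\,a_{ij}(E_i,E_j)\,(\partial_{E_i}-\partial_{E_j})\;,
  \end{equation*}
  where $a_{ij}$ is the Green--Kubo integral of the energy current between $i$ and $j$ in the uncoupled system. In this diffusion no energy ever vanishes.

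  Suppose that $N\geq3$ and that the pairs for which $V_{ij}$ is not a sum of one-particle potentials form a connected graph. Then the infinite time average of every bounded continuous observable converges in probability, as $\eps\to0$, to its microcanonical average.
\end{theorem}

For a ring of cells, and under a non-degeneracy condition, we also show that the heat conductivity of the limit is bounded above and below uniformly in the length of the ring (Theorem~\ref{thm_cond}).

Our starting point is Grigo's derivation of Haff's law \cite{Gr}. There the speed is treated as a slow variable that acts back on the billiard. An invariant cone, narrow in the slow direction, makes it possible to shadow the motion by that of the unperturbed billiard, and the limit is identified through a martingale problem. The method goes back to Dolgopyat \cite{Do} and to Chernov and Dolgopyat \cite{CD1,CD2}. We follow this plan and meet three obstacles.

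First, the averaged current vanishes, so its expectation is needed up to an error $o(\eps)$. Shadowing is not that accurate, because tangential collisions destroy it with probability of order $\eps$. We therefore shadow twice, in two separated intervals of time, and show that the errors cancel in the second difference (Lemma~\ref{lem_second}). Second, unstable manifolds have dimension $N$ and are cut by the singularities of all particles. We avoid a growth lemma for them. The invariance of the Liouville measure and the growth lemma for one uncoupled particle turn out to suffice. Third, in the plane an energy near zero behaves like the square of a two-dimensional Bessel process, which is the borderline case for reaching zero. This is handled by a capacity estimate.

The only substantial result on billiards that we quote is the exponential mixing of \cite{BDL}. The other estimates are proved below.

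\section{Description of the flow}
\label{sect_flow}

For $i=1,\dots,N$ let $Q_i$ be the two-dimensional torus with finitely many disjoint convex scatterers removed. Their boundaries are $C^\infty$ and have positive curvature. The horizon is finite, i.e.\ every straight line meets the interior of a scatterer. A bond is an ordered pair $b=(i,j)$ with $i\neq j$, and we fix a set of bonds containing each unordered pair at most once. The Hamiltonian is
\begin{equation*}
  H_\eps=\sum_i\frac{|p_i|^2}{2}+\eps\sum_bV_b(q_i,q_j)\;,\qquad q_i\in Q_i\;,
\end{equation*}
with $C^\infty$ potentials $V_b$ and specular reflection at $\partial Q_i$. By the usual recurrence argument, almost every orbit has finitely many collisions in finite time, none of them tangential. The flow preserves the Lebesgue measure $m$.

We write $p_i=v_i\uu_i$ with $\uu_i=(\cos\theta_i,\sin\theta_i)$, and $E_i=v_i^2/2$, so that $m=\prod dq_i\,d\theta_i\,dE_i$. A state is $x=(q,\theta,v)$. The uniform average over $(q,\theta)$ at given energies is denoted by $\langle\cdot\rangle_E$. Put $F_i=-\nabla_i\sum_bV_b$, and introduce the local energies, the currents and the transported heat
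\begin{equation*}
  h_i=E_i+\frac\eps2\sum_{b\ni i}V_b\;,\quad
  j_b=\frac12\big(p_i\cdot\nabla_iV_b-p_j\cdot\nabla_jV_b\big)\;,\quad
  Y_b(t)=\eps\int_0^tj_b\,dt'\;.
\end{equation*}
The slow variable is $X=(h,Y)$. It satisfies
\begin{equation}
  \label{eqn_slow}
  \dot X=\eps\sum_bj_b\,d_b\;,
\end{equation}
where the vector $d_b$ has the entries $-1,1,1$ in the places of $h_i,h_j,Y_b$ and is zero elsewhere. We write $\partial_b$ for the derivative along $d_b$. On functions of the energies $\partial_b=\partial_{E_j}-\partial_{E_i}$.

By \cite[Corollary~1.3]{BDL}, correlations of H\"older observables under the unit speed billiard flow in $Q_i$ decay exponentially, with a constant proportional to the product of their H\"older norms. Cutting off near the boundary shows that no matching condition at collisions is needed. Applying this to one particle at a time, we obtain for the uncoupled flow
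\begin{equation}
  \label{eqn_mixing}
  \big|\langle f(x(0))\,g(x(t))\rangle_E-\langle f\rangle_E\langle g\rangle_E\big|
  \leq C e^{-|t|/C}\,\|f\|_{C^1}\|g\|_{C^1}\;,
\end{equation}
uniformly for $E$ in compact subsets of $(0,\infty)^N$. In particular, we can use the uncoupled flow to define
\begin{equation*}
  a_b(E)=\int_0^\infty\langle j_b(t)\,j_b(0)\rangle_E\,dt\;,\qquad
  \cL=\sum_b\partial_b\,a_b\,\partial_b\;.
\end{equation*}
We call $b$ \emph{active} if $V_b$ is not the sum of a function of $q_i$ and a function of $q_j$.

\begin{lemma}[Green--Kubo coefficients]
  \label{lem_GK}
  The following hold.
  \begin{enumerate}[(a)]
    \item For all bonds $b,b'$ and every particle $k$
    \begin{equation*}
      \int_0^\infty\!\langle j_b(t)j_{b'}(0)\rangle_E\,dt=\delta_{bb'}a_b\;,\qquad
      \int_0^\infty\!\langle j_b(t)\,(p_k\cdot F_k)(0)\rangle_E\,dt=a_b\,\partial_bE_k\;.
    \end{equation*}
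    \item The function $a_b$ depends on $(E_i,E_j)$ only. It is $C^2$, homogeneous of degree $\frac12$, and $0\leq a_b\leq C\min(E_i,E_j)\,(E_i+E_j)^{-1/2}$.
    \item If $b$ is active, then $a_b$ vanishes for at most finitely many values of $E_i/E_j$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Write $V_b$ as the sum of one-particle potentials and a function $V_b^\circ$ that has mean zero in each variable. Then $j_b$ differs from $p_i\cdot\nabla_iV_b^\circ$ by the time derivative of a smooth function of $q$. By time reversal $\langle j_b(t)j_{b'}(0)\rangle_E$ is even in $t$, and time derivatives do not contribute to its integral over $\R$. If $b\neq b'$, then some particle belongs to $b$ and not to $b'$, and averaging over it gives zero. This proves the first identity. For the second use
  \begin{equation*}
    p_k\cdot F_k=\sum_{b'}j_{b'}\,\partial_{b'}E_k-\frac12\frac{d}{dt}\sum_{b'\ni k}V_{b'}
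  \end{equation*}
  and $\langle j_bV_{b'}\rangle_E=0$.

  Let $W(r,r')$ be the autocorrelation of $V_b^\circ$ when particle $i$ travels the distance $r$ and particle $j$ the distance $r'$. For $k,l\leq2$ the derivative $\partial_r^k\partial_{r'}^lW$ is again a correlation of two smooth functions with mean zero in each variable, because we can place at most one derivative per particle on each factor. Hence it is continuous and $O(e^{-(|r|+|r'|)/C})$. Now
  \begin{equation*}
    a_b=-\frac{v_i}{2}\int_\R(\partial_r^2W)\Big(r,\frac{v_j}{v_i}\,r\Big)\,dr\;.
  \end{equation*}
  This formula and the one with $i,j$ exchanged give the regularity, the homogeneity and the upper bound in (b). In terms of the Fourier transform $\hat W\geq0$ it reads
  \begin{equation}
    \label{eqn_spectral}
    a_b=\mathrm{const}\,\frac{v_i^2}{v_j}\int_\R\omega^2\,\hat W\Big(\omega,-\frac{v_i}{v_j}\,\omega\Big)\,d\omega\;.
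  \end{equation}
  If $b$ is active, then $\hat W$ is real analytic and not identically zero. It can vanish on a line through the origin only if its Taylor polynomial of lowest order does. This proves (c).
\end{proof}

Until the end of Section~\ref{sect_approx} we only consider orbits on which all speeds stay in a fixed compact subset of $(0,\infty)$. Constants may depend on this set, and $\eps$ is small. Our comparisons change speeds by $o(1)$, and we enlarge the set accordingly without comment. The paths then have curvature $O(\eps)$. So the time between two collisions of the same particle is bounded away from $0$ and $\infty$. We put
\begin{equation*}
  L=(\log\eps)^2\;,\qquad\delta=\eps^{1/(N+3)}\;,
\end{equation*}
and write $A\lesssim B$ for $|A|\leq CL^CB$. We also fix a smooth $\psi\geq0$, supported in $[-1,1]$, with $\sum_{S\in\mathbb Z}\psi(t-S)=1$.

We shall compare the flow with slightly modified ones. A \emph{protocol} is an evolution
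\begin{equation}
  \label{eqn_protocol}
  \dot q_i=v_i\uu_i\;,\quad
  \dot\theta_i=\eps(t)\,\frac{F_i\cdot\uu_i^\perp}{v_i}\;,\quad
  \dot v_i=\eps(t)\,F_i\cdot\uu_i+w_i\,\psi(t-t_*)
\end{equation}
with specular reflections. The \emph{coupling} $\eps(t)\in[0,\eps]$ is smooth, has derivative $O(\eps)$, and vanishes after a time $T\leq C\eps^{-2}$. The \emph{drive} $w$ satisfies $|w|\leq\delta$ and acts before $T$. We also allow two \emph{kicks} $x\mapsto x+z$ with $|z|\leq\eps^2$ at fixed times before $T$. An orbit that is kicked out of the table is discarded.

Each particle is followed up to its $n$-th collision, where $n=\lceil\eps^{-3}\rceil$, and is then removed. This happens long after the coupling has ended. We denote by $\bar\theta_i$ its direction after that collision.

The following are called \emph{events}, and each has a \emph{margin} $g$.
\begin{itemize}
  \item A collision. Its margin is $c=|\uu_i\cdot\nn|$, where $\nn$ is the outer normal of the scatterer.
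  \item A positive local minimum of the distance from a particle to a scatterer, below a small fixed number $g_*$. Its margin is that distance.
  \item Time $0$, and the moments before and after a kick. The margin is the least distance from a particle to a scatterer.
\end{itemize}
The number of events per unit time is bounded. An orbit is \emph{non-singular} if all its margins are positive.

A variation $\xi$ of an orbit, taken at a fixed time, has the components
\begin{equation*}
  \alpha_i=d\theta_i\;,\quad\beta_i=dq_i\cdot\uu_i^\perp\;,\quad\zeta_i=dq_i\cdot\uu_i\;,\quad\nu_i=dv_i\;.
\end{equation*}
We write $\xi=(\alpha,y)$ with $y=(\beta,\zeta,\nu)$, and we reverse the signs of $\alpha_i,\beta_i$ at each collision of particle $i$. Between collisions
\begin{equation}
  \label{eqn_flight}
  \dot\alpha_i=0\;,\quad\dot\beta_i=v_i\alpha_i\;,\quad\dot\zeta_i=\nu_i\;,\quad\dot\nu_i=0
  \qquad\text{up to }O(\eps(t)|\xi|)\;.
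\end{equation}
At a collision let $dr$ and $dt$ be the variations of its arc length coordinate and of its time, and let $\varsigma=\uu_i\cdot\nn^\perp$. On both sides of the collision $dq_i+v_i\uu_i\,dt=\nn^\perp dr$, so that
\begin{equation}
  \label{eqn_collision_data}
  \beta_i=\pm c\,dr\;,\qquad v_i\,dt=\varsigma\,dr-\zeta_i\;.
\end{equation}
Hence $\beta_i$ and $\zeta_i$ do not jump. Now differentiate the law of reflection, using
$\dot\theta_i^++\dot\theta_i^-=-2\eps(t)\,\varsigma\,F_i\cdot\nn/v_i$ and $\dot v_i^+-\dot v_i^-=2\eps(t)\,c\,F_i\cdot\nn$. One finds that a collision acts in two stages. The first changes $\alpha_i$ and $\nu_i$ by $\eps(t)$ times linear forms in $(\beta_i,\zeta_i)$. The second is the \emph{shear}
\begin{equation}
  \label{eqn_shear}
  \alpha_i^+=\alpha_i^-+\frac{2\cK}{c}\,\beta_i\;,\qquad
  \cK=\text{curvature}+\eps(t)\,\frac{\varsigma^2F_i\cdot\nn}{v_i^2}\;.
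\end{equation}
Apart from the displayed factor $1/c$, all coefficients are smooth functions of the state and the collision point, also at $c=0$. A kick acts on $\xi$ as the identity plus $O(|z|)$.

Near a non-singular orbit the flow is smooth in the initial point and in the parameters of the protocol, as long as the order of the collisions is fixed. The linear maps belonging to collisions of different particles commute. Hence the flow is $C^1$, with a locally Lipschitz derivative, even where that order changes. In what follows simultaneous collisions may be taken in either order, and second derivatives are understood almost everywhere.

\section{Invariant cone fields}
\label{sect_cones}

A \emph{front} is a product of $N$ curves $\theta_i\mapsto(q_i(\theta_i),\theta_i,v_i)$ with constant speeds and
\begin{equation*}
  \frac{dq_i}{d\theta_i}=R_i\,\uu_i^\perp\;,\qquad C^{-1}\leq R_i\leq C\;,\qquad\Big|\frac{dR_i}{d\theta_i}\Big|\leq C\;.
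\end{equation*}
Unless stated otherwise we foliate the initial conditions by the fronts $q_i=q_i^0+\uu_i$. The conditional measure of $m$ on them is $d\theta$.

The image of a front is no longer a product. We show that its tangent space stays in a cone of opening $O(\eps)$ around the tangent spaces of products. We write it as a graph $y=M(t)\alpha$ with blocks $M^\beta,M^\zeta,M^\nu$. We put $R_i=M^\beta_{ii}$ and denote by $\check M$ the collection of all other entries.

\begin{lemma}[Invariance and expansion]
  \label{lem_cone}
  There is $\gamma>0$ such that the following holds for every protocol and every non-singular orbit starting on a front. The matrix $M(t)$ is defined at all times, $|R_i|\leq C$, and $R_i\geq C^{-1}$ just before each collision of particle $i$. Furthermore
  \begin{equation*}
    |\check M(t)|\leq C\eps\,e^{-3\gamma(t-T)_+}\;,
  \end{equation*}
  and the images of a tangent vector of the front satisfy
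  \begin{equation*}
    |\alpha(t')|\leq Ce^{-3\gamma(t-t')}|\alpha(t)|\qquad\text{for }t'\leq t\;.
  \end{equation*}
  Once particle $i$ has been removed, we only consider vectors with $d\bar\theta_i=0$ and delete its rows and its column.
\end{lemma}
\begin{proof}
  As long as $M$ is bounded, \eqref{eqn_flight} gives $\dot R_i=v_i+O(\eps)$ and $\dot M^\zeta=M^\nu+O(\eps)$, and all other entries have derivative $O(\eps)$. A kick or the first stage of a collision changes $M$ by $O(\eps)$. Solving \eqref{eqn_shear} gives $\alpha^-=P\alpha^+$ and $M^+=M^-P$, where $P$ differs from the identity in row $i$ only:
  \begin{equation}
    \label{eqn_P}
    P_{ii}=\lambda:=\frac{c}{c+2\cK R_i}\;,\qquad
    P_{ij}=-\frac{2\cK M^\beta_{ij}}{c+2\cK R_i}\quad(j\neq i)\;.
  \end{equation}
  Thus the entries in the $i$-th column of $M$ or in the $i$-th row of $M^\beta$ are multiplied by $\lambda$. The others change by $O(|\check M|^2)$.

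  Suppose that $|\check M|\leq\eps^{2/3}$ up to some time. After a collision of particle $i$ we have $0<R_i<1/(2\cK)$, and until the next one $R_i$ grows at the rate $v_i$, up to an error $O(\eps)$. This gives the bounds on $R_i$, and shows that $\lambda\leq\lambda_0$ for a constant $\lambda_0<1$. So each column of $\check M$ is contracted by $\lambda_0$ at bounded intervals of time. The term $M^\nu$ in $\dot M^\zeta$ acts within columns and causes linear growth only. All remaining terms are $O(\eps)$ per unit time. Hence $|\check M|\leq C\eps$, and the assumption is never violated. After time $T$ the only remaining terms are the quadratic ones, so $\check M$ decays exponentially.

  Finally, over a sufficiently long bounded interval the map $\alpha(t)\mapsto\alpha(t')$ is within $O(\eps)$ of a diagonal matrix with entries in $[0,\lambda_0]$. This gives the last claim if $\gamma$ is small.
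\end{proof}

\section{Dynamics of unstable fronts}
\label{sect_fronts}

Consider two protocols that agree outside an interval $I\subset[0,T]$ with $T-\min I\leq CL$. Interpolate linearly between them with a parameter $s\in[0,1]$. Let $\sigma_\perp\geq\eps^2$ bound the differences of their couplings and kicks, and let $\sigma\geq\sigma_\perp$ also bound the difference of their drives. If there are kicks, we require that they lie in $I$ and that $\sigma=\sigma_\perp$.

We match orbits of different protocols by keeping the final directions fixed. On a front the matrix $\partial\bar\theta/\partial\theta$ is invertible by Lemma~\ref{lem_cone}. So on the non-singular orbits there is a unique locally Lipschitz vector field
\begin{equation*}
  \D=\partial_s+Z\cdot\partial_\theta\qquad\text{with}\qquad\D\bar\theta=0\;.
\end{equation*}
This is a finite time form of the splitting of a perturbation into an unstable and a center-stable part, familiar from \cite{Ru}. Let $J(t',t)=|\det\partial\theta(t')/\partial\theta(t)|$ along the front, with the convention $\theta(\infty)=\bar\theta$, and let $J=J(0,\infty)$. The flow of $\D$ from $s=0$ to $s=1$ is injective where it is defined, and its Jacobian is the ratio of the values of $J$ at the two ends.

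From now on $\xi(t)=\D x(t)$. We put
\begin{equation*}
  \Theta(t)=\sigma_\perp\,e^{-\gamma\dist(t,I)}+\eps\sigma\,e^{-\gamma\dist(t,[\min I,T])}\;.
\end{equation*}
The next lemma says that, long after $I$, matched particles follow the same paths up to $\eps\sigma$, although their timing differs by $\sigma$.

\begin{lemma}[Shadowing and distortion bounds]
  \label{lem_shadow}
  Along every non-singular orbit the following hold.
  \begin{enumerate}[(a)]
    \item The quantities $\xi(t)$ and $\D M(t)$, and the derivative $\D t$ of the time $t$ of an event, are $\lesssim\sigma\,(1+(t-T)_+)$. Before $I$ they are $\lesssim\Theta(t)$.
    \item The components $\alpha(t)$ and $\beta(t)$, and the derivative $\D g$ of the margin of an event at time $t$, are $\lesssim\Theta(t)$.
    \item If $t'<t''\leq\infty$ are not collision times, then
    \begin{equation*}
      \D\log J(t',t'')\lesssim\int_{t'}^{t''}\Theta(t)\,dt+\sum_{\text{events in }[t',t'']}\frac{\Theta(t)}{g}\;.
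    \end{equation*}
  \end{enumerate}
\end{lemma}
\begin{proof}
  Put $\hat y=y-M\alpha=(\hat\beta,\hat\zeta,\hat\nu)$. It vanishes before $I$. Afterwards it solves a linear equation that does not involve $\alpha$. Between collisions
  \begin{equation}
    \label{eqn_yhat}
    \dot{\hat\beta},\ \ \dot{\hat\zeta}-\hat\nu=O\big(\eps(t)|\hat y|+\sigma_\perp1_I\big)\;,\qquad
    \dot{\hat\nu}=O\big(\eps(t)|\hat y|+\sigma1_I\big)\;.
  \end{equation}
  Kicks and first stages of collisions produce jumps $O(\eps|\hat y|+\sigma_\perp1_I)$, and none after $T$. At a shear, $\alpha^-$ is obtained from $P\alpha^+$ by subtracting $2\cK\hat\beta_i/(c+2\cK R_i)$ from its $i$-th entry. Therefore $\hat\beta_i$ is multiplied by $\lambda$, and the other components of $\hat y$ change by $O(|\check M||\hat\beta_i|)$. Note that $1/c$ has disappeared.

  Only a time $O(L)$ passes between $\min I$ and $T$, so $\hat y\lesssim\sigma$ up to time $T$. The contraction of $\hat\beta$ then gives $\hat\beta\lesssim\Theta$ at all times, and after $T$ the vector $\hat y$ grows at most linearly. We now solve for $\alpha$ backwards from $\D\bar\theta=0$. The sources are $O(|\hat\beta|+\eps|\hat y|1_{t\leq T}+\sigma_\perp1_I)$, so Lemma~\ref{lem_cone} gives $\alpha\lesssim\Theta$. This proves the claims about $\xi$.

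  At a collision, \eqref{eqn_collision_data} and \eqref{eqn_shear} give $2\cK|\D r|=|\alpha_i^+-\alpha_i^-|\lesssim\Theta$. The bound on $\D t$ follows from \eqref{eqn_collision_data}, and
  \begin{equation*}
    |\D c|\leq C\,(|\alpha_i|+|\D r|+\eps(t)|\D t|)\lesssim\Theta\;.
  \end{equation*}
  At a local minimum of the distance we have $\D g=\pm\beta_i$. Also $|\D t|\leq C|\xi|$, because the second time derivative of the distance is bounded below. For the remaining events $|\D g|\leq C|\xi|\lesssim\Theta$, since $\hat y(0)=0$ and since $\Theta\geq\sigma$ at kicks.

  Next we differentiate the evolution of $M$. Its linearization multiplies $\D M$ on the left by the forward propagator of $\hat y$, and on the right by the backward propagator of $\alpha$. The former grows more slowly than $e^{\gamma t}$, so $\D M$ is damped at the rate $2\gamma$. The coefficients in \eqref{eqn_P} are smooth up to $c=0$. Hence the sources are $O(|\xi|+|\D r|+|\D t|+\sigma_\perp1_I)$, and $\D M(0)=O(|\alpha(0)|)$. This completes (a) and (b).

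  For (c) we need a better bound on $\varrho_i=\D R_i-\zeta_i$. Every term in the evolution of $R_i$ that is absent for a single uncoupled particle contains a factor $\eps(t)$, a kick, or two entries of $\check M$. By (a) and Lemma~\ref{lem_cone}, the derivative of such a term is $\lesssim\Theta$. Between collisions both $\D R_i$ and $\zeta_i$ grow at the rate $\nu_i$, up to errors $\lesssim\Theta$. At a collision of particle $i$, the derivative of the value of $R_i$ at the moving collision time is, on either side and up to such errors,
  \begin{equation*}
    \D R_i+v_i\,\D t=\varrho_i+\varsigma\,\D r\;.
  \end{equation*}
  Differentiating $R_i^+=cR_i^-/(c+2\cK R_i^-)$ gives $\varrho_i^+-\lambda^2\varrho_i^-\lesssim\Theta$. Hence $\varrho_i\lesssim\Theta$, and therefore $\D\log\lambda\lesssim\Theta/c$. Finally, $\log J(t',t'')$ is the sum of $\log\lambda$ over the collisions, plus sums and integrals of smooth functions of the state and $M$ that contain a factor $\eps(t)$ or a kick. This proves (c).
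\end{proof}

Call an orbit \emph{safe} if all its margins are at least $\eps^7$. For an interval $K\subset[0,T]$ of length $O(L)$ let
\begin{equation*}
  g_K=\min\Big\{g_*,\ \min_{\text{events}}g\,e^{\gamma\dist(t,K)}\Big\}\;.
\end{equation*}
This is a locally Lipschitz function of non-singular orbits. On safe orbits only events within distance $C|\log\eps|$ of $K$ can contribute to it. If $I_0\supset[\min I,T]$ has length $O(L)$, then on safe orbits Lemma~\ref{lem_shadow} gives, for every margin $g$,
\begin{equation}
  \label{eqn_matching}
  \D\log g\,,\ \ \D\log J\lesssim\frac{\sigma_\perp}{g_I}+\frac{\eps\sigma}{g_{I_0}}\lesssim\frac{\sigma}{g_I}\quad\text{if }I_0=I\;,
\end{equation}
where the first inequality holds for every such $I_0$. The same bounds, with $\sigma$ added, hold for $\D\log g_K$. When $\sigma=\sigma_\perp$ we enlarge $I$ so that it ends at $T$, and take $I_0=I$.

An integral curve of $\D$ can end only if a margin tends to zero. So if all margins are at least $\eps^6$ and the bound in \eqref{eqn_matching} is at most $L^{-C}$ for a large $C$, then the curve exists for all $s\in[0,1]$. Along it the margins, the numbers $g_K$ and the Jacobian $J$ change by factors $1+o(1)$. It remains to see how often margins are small.

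\begin{lemma}[One small margin]
  \label{lem_one}
  For every protocol, the orbits with a margin below $2\eps^6$ have measure $O(\eps^3)$, and $m\{g_K<\eta\}\lesssim\eta$ for all $\eta>0$.
\end{lemma}
\begin{proof}
  A protocol changes $m$ by a bounded factor only. The flux of $m$ through the collisions with $c<\eta$ is $O(\eta^2)$. The flux through the set where $\uu_i\cdot\nn=0$ at a distance below $\eta$ from a scatterer is $O(\eta)$. The $\eta$-neighborhood of the boundary has measure $O(\eta)$. So a margin below $\eta$ occurs in a given unit interval of time with measure $O(\eta)$. Now sum over the $O(\eps^{-3})$ unit intervals.
\end{proof}

To estimate the probability of two small margins we use a form of the classical growth lemma \cite[Chapter~5]{CM}. We include a short proof by bounded variation.

\begin{lemma}[Growth lemma for one particle]
  \label{lem_growth}
  Let one uncoupled particle start on a front inside its table, with $\theta$ uniformly distributed on an interval of length between $C^{-1}$ and $C$. For every $k$, the probability that its $k$-th flight or the collision ending it has a margin below $\eta$ is $O(\eta)$, uniformly in $k$.
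\end{lemma}
\begin{proof}
  After $k$ collisions the rays form finitely many diverging families, each parametrized by $\theta$. Let $\mathcal V_k$ be the sum of the total variations of their densities, including the jumps at the endpoints. The next collision cuts a family at the rays whose first contact is tangential, and multiplies the density by $\lambda\leq\lambda_0$. On each piece $\lambda$ is a uniformly Lipschitz function of the outgoing direction, because differentiating $R^+=\lambda R^-$ contracts the derivative of $R$ by $\lambda^3$.

  Since the rays diverge, a family crosses the tangent lines of a scatterer ahead of it uniformly transversally. In particular the number of cuts is bounded. Consider a short interval of length $l$. On each of its pieces the outgoing direction ranges over a length $O(\sqrt l)$. Every cut has an adjacent piece on which $c\to0$ at the cut, and no piece has $c\to0$ at both ends. So $\lambda=O(\sqrt l)$ on all pieces but one. Hence the image of the indicator of the interval has variation at most $2\lambda_0+O(\sqrt l)$. For intervals of any length this gives the bound $2\lambda_1+Cl$ with a constant $\lambda_1<1$. Writing a density as the integral of the indicators of its level sets, we obtain $\mathcal V_{k+1}\leq\lambda_1\mathcal V_k+C$.

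  Thus the suprema of the densities have a bounded sum. By transversality, the rays of a family with a margin below $\eta$ in the next flight form a set of length $O(\eta)$.
\end{proof}

\begin{lemma}[Two small margins]
  \label{lem_two}
  Consider a protocol without kicks. Let $I_1$, $I_2$ be intervals in $[T-CL,T]$ with $\min I_1\geq L$ and $\min I_2\geq\max I_1+L$. Then for $\eta_1,\eta_2\geq\eps$
  \begin{equation*}
    m\{g_{I_1}<\eta_1,\ g_{I_2}<\eta_2\}\lesssim\eta_1\eta_2\;.
  \end{equation*}
\end{lemma}
\begin{proof}
  By Lemma~\ref{lem_one} we may assume that $\eta_1,\eta_2$ are small and that the orbit is safe. Then some particle $i$ has a margin below $\eta_1$ near $I_1$, and there is a margin below $\eta_2$ near $I_2$.

  In a unit interval of time, a particle is within distance $d$ of the boundary during a bounded number of intervals of total length $O(\sqrt d)$. So there is a time $t$ from a fixed fine grid, after the first event and before particle $i$ meets another scatterer, at which all particles are at distance at least $C^{-1}$ from the boundary. At that time the line of motion of particle $i$ is within $C\eta_1$ of a line that touches a scatterer at a distance between $C^{-1}$ and $C$ behind the particle. Let $A$ be the set of such states. There are $O(L)$ choices of $t$. By the quasi-invariance of $m$, it suffices to estimate the measure of those points of $A$ which, when started at time $t$, have $g_{[t,T]}<\eta_2$.

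  Write $q_i=z\,\uu_i^\perp+r\,\uu_i$, and let $z=z_*(\theta_i)$ describe the tangent lines in question. The curves with $z-z_*(\theta_i)$ constant and $dr/d\theta_i=z$ satisfy $dq_i/d\theta_i=(r+z_*')\,\uu_i^\perp$. Here $r+z_*'$ is the distance past the point of tangency. For the other particles use unit circles. In this way $A$ is covered by a bounded number of sets of measure $O(\eta_1)$. Each is foliated by fronts that lie inside the tables, over a cube of fixed size, with uniform conditional measures.

  Fix one of these fronts, and put $\eta=L^C\eta_2$ with a large $C$. First set the coupling to zero. The drive does not alter the paths. So by Lemma~\ref{lem_growth} the conditional probability that $g_{[t,T]}<\eta'$ is $\lesssim\eta'$ for all $\eta'$. Take the points with $g_{[t,T]}\geq\eta$ that have all margins at least $\eps^6$ and lie at distance at least $\eta$ from the boundary of the cube. Their complement has probability $\lesssim\eta$. Now restore the coupling along the flow of $\D$, with $\sigma=\sigma_\perp=\eps$. These points stay in the cube and keep $g_{[t,T]}\geq\eta/2$. By \eqref{eqn_matching} their measure changes by $\lesssim\eps$. So for the given protocol the conditional probability of $g_{[t,T]}<\eta_2$ is $\lesssim\eta_2$.
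\end{proof}

\section{Billiard approximation}
\label{sect_approx}

Let $\rho$ be a compactly supported $C^1$ function of the initial state, and write $\EE G=\int G\rho\,dm$. We call a function $G$ of the orbit \emph{regular on} an interval $K\subset[0,T]$ if it depends on the orbit during $K$ only, is locally Lipschitz on non-singular orbits, and satisfies
\begin{equation*}
  G\lesssim1\;,\qquad
  dG\lesssim\sup_K|\xi|+\int_K|\xi|\,dt+\sum_{\text{collisions in }K}|dt|
\end{equation*}
for every variation. Bounded Lipschitz functions of the path of $X$ are regular. So are iterated integrals of smooth observables over a time $O(L)$, and products of regular functions. In every expectation below, the integrand vanishes unless the speeds stay in our compact set.

\begin{lemma}[First differences]
  \label{lem_first}
  Let $G$ be regular, and consider two protocols as in Section~\ref{sect_fronts} with $\sigma=\sigma_\perp\leq\eps$. The two values of $\EE G$ differ by $\lesssim\sigma\|\rho\|_{C^1}$.
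\end{lemma}
\begin{proof}
  Apply the flow of $\D$ to the orbits with all margins at least $\eps^6$ and $g_I\geq L^C\sigma$. The image contains all orbits of the second protocol that satisfy these bounds with a factor $2$ to spare. By Lemma~\ref{lem_one} the unmatched orbits have measure $\lesssim\sigma$ on both sides. On matched orbits $G\rho$ changes by $\lesssim\sigma\|\rho\|_{C^1}$, and the Jacobian differs from $1$ by $\lesssim\sigma/g_I$. The integral of $1/g_I$ over these orbits is $\lesssim1$.
\end{proof}

Suppose that $G$ depends on the orbit after some time $t'$. Then $\langle G\rangle_v$ denotes its average when the protocol is started at time $t'$ with speeds $v$ and uniform $(q,\theta)$.

\begin{lemma}[Equidistribution]
  \label{lem_equi}
  Consider a protocol without kicks. Suppose that the coupling and the drive vanish on $[t,t']\subset[T-CL,T]$, where $t'-t\geq L/2$. If $\Phi$ is regular on $[0,t]$ and $G$ is regular on $[t',T]$, then
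  \begin{equation*}
    \EE[\Phi G]-\EE\Big[\Phi\int\langle G\rangle_{v(t)+z}\,\pi(dz)\Big]\lesssim\eps^2\;.
  \end{equation*}
  Here $\pi$ is a probability measure that depends only on $\eps$ and is supported in $|z|\leq2\eps^2$.
\end{lemma}
\begin{proof}
  Insert independent random kicks at $t$ and $t'$, distributed by a smooth mollifier at the scale $\eps^2$. By Lemma~\ref{lem_first} this costs $\lesssim\eps^2$. The expectation becomes the correlation at time $t'-t$, under the uncoupled flow, of two functions. One is the mollified density of $x(t)$ weighted by $\Phi$, and the other is the mollified $G$. Their $C^1$ norms are at most $\eps^{-C}$. By \eqref{eqn_mixing}, for each $v$ we may replace the correlation by the product of the averages. Mollification changes these averages by a convolution in $v$, apart from a boundary layer of measure $O(\eps^2)$.
\end{proof}

Fix a time $S$ with $6L\leq S\leq C\eps^{-2}$, and put
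\begin{equation*}
  t_0=S-6L\;,\qquad T=S+2\;,\qquad U_b=\int\psi(t-S)\,j_b(t)\,dt\;.
\end{equation*}
Let $\Phi$ be regular on $[0,t_0]$. We may end the coupling during $[S+1,T]$ without affecting $\Phi U_b$. Since $\langle j_b\rangle_E=0$, the two lemmas give $\EE[\Phi U_b]\lesssim\eps$. Our task is to find the term of order $\eps$.

For this purpose we use a family of protocols with two parameters $(s_1,s_2)\in[0,1]^2$. Let
\begin{equation*}
  I_0=[t_0,T]\;,\qquad I_1=[t_0+L,t_0+2L]\;,\qquad I_2=[t_0+4L,T]\;.
\end{equation*}
On $I_k$ the coupling is multiplied by $1-s_k$, for $k=1,2$, with smooth transitions in the first and last unit of time of $I_1$ and in the first unit of $I_2$. In addition there is a drive $s_1w$ with $t_*=t_0+L+2$. Denote the value of $\EE[\Phi U_b]$ by $\mathcal F(s_1,s_2)$. The original flow corresponds to $(0,0)$. We write $\Delta_k$ for the difference between $s_k=1$ and $s_k=0$.

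\begin{lemma}[Second differences]
  \label{lem_second}
  Uniformly in $|w|\leq\delta$ we have $\Delta_1\Delta_2\mathcal F\lesssim\eps\,\delta^{1/4}$.
\end{lemma}
\begin{proof}
  Let $\D_1$ and $\D_2$ be the two vector fields. They commute, since both preserve $\bar\theta$. For the first $\sigma_\perp=\eps$ and $\sigma=\delta$, and for the second $\sigma_\perp=\sigma=\eps$. Write $g_k=g_{I_k}$ and $G=\rho\,\Phi U_b$. By Lemma~\ref{lem_shadow}, $\D_1G\lesssim\delta$ and $\D_2G\lesssim\eps$. The derivatives of $\rho\Phi$ are \emph{negligible}, by which we mean smaller than any power of $\eps$.

  Whenever we match orbits, we discard those with a margin below $\eps^6$ or with $g_0<\eps\delta^{1/2}$. As in Lemma~\ref{lem_first}, this costs $\lesssim\eps\delta^{1/2}$ in each protocol involved. On the remaining orbits \eqref{eqn_matching} gives
  \begin{equation}
    \label{eqn_two_fields}
    \D_1\log g\,,\ \D_1\log J\lesssim\frac{\eps}{g_1}+\frac{\eps\delta}{g_0}\;,\qquad
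    \D_2\log g\,,\ \D_2\log J\lesssim\frac{\eps}{g_2}\;.
  \end{equation}
  Since $g_1$ and $g_2$ involve only events near $I_1$ and $I_2$, respectively, we also have
  \begin{equation}
    \label{eqn_cross}
    \D_1\log g_2\lesssim\frac{\eps\delta}{g_0}+\delta\lesssim\delta^{1/2}\;,\qquad
    \D_2\log g_1\ \text{ is negligible}\;.
  \end{equation}

  Put $\eta=\eps\delta^{-1/4}$ and $\chi_k=\chi(g_k/\eta)$, where $\chi$ increases linearly from $0$ to $1$ on $[1,2]$ and is constant elsewhere. Orbits with $g_k\geq\eta/2$ can be continued along $\D_k$, in either direction, and all the $g$'s change by factors $1+o(1)$. We split $G$ into four parts.

  The part $(1-\chi_1)(1-\chi_2)G$ has integral $\lesssim\eta^2$ for each protocol, by Lemma~\ref{lem_two}.

  For the part $(1-\chi_1)\chi_2G$ we fix $s_1$ and match along $\D_2$. The integrand, including the Jacobian, changes by $\lesssim\eps/g_2$. It vanishes unless $g_1\leq3\eta$ and $g_2\geq\eta/2$. Lemma~\ref{lem_two}, applied to dyadic values of $g_2$, shows that $\Delta_2$ of the integral is $\lesssim\eps\eta$.

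  For the part $\chi_1(1-\chi_2)G$ we fix $s_2$ and match along $\D_1$. By \eqref{eqn_two_fields} and \eqref{eqn_cross} the integrand changes by $\lesssim\eps/g_1+\delta^{1/2}$. It vanishes unless $g_1\geq\eta/2$ and $g_2\leq3\eta$. By Lemmas~\ref{lem_one} and~\ref{lem_two}, $\Delta_1$ of the integral is $\lesssim\eps\eta+\delta^{1/2}\eta$.

  There remains $\chi_1\chi_2G$. Orbits of the protocol $(0,0)$ with $g_1,g_2\geq\eta/2$ can be continued over the whole square, and we pull all four integrals back to them. For such an orbit choose $t_m\in[t_0+3L,t_0+3L+1]$ at distance at least $C^{-1}$ from all collision times. No collision crosses $t_m$ during the continuation. The integrand is $A_1A_2G$, where $A_1$ is $\chi_1$ times the ratio of $J(0,t_m)$ to its value at $(0,0)$, and $A_2$ is formed in the same way from $\chi_2$ and $J(t_m,\infty)$. Both factors are bounded. By Lemma~\ref{lem_shadow}(c), $\D_2A_1$ is negligible and
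  \begin{equation*}
    \D_1A_1\lesssim\delta^{1/4}\;,\qquad
    \D_2A_2\lesssim\frac{\eps}{g_2}\;,\qquad
    \D_1A_2\lesssim\frac{\eps\delta}{g_0}+\delta\,1_{g_2\leq3\eta}\;.
  \end{equation*}
  So at a cost $\lesssim\eps\delta+\delta\eta$ in the integral we may replace $A_1$ by $A_1(s_1,0)$ and $A_2$ by $A_2(0,s_2)$. Then
  \begin{equation*}
    \Delta_1\Delta_2(A_1A_2G)\lesssim\delta^{1/4}\,\frac{\eps}{g_2}+|\Delta_1\Delta_2G|\;.
  \end{equation*}
  The first term has integral $\lesssim\eps\delta^{1/4}$. We finish by showing that $\Delta_1\Delta_2U_b\lesssim\eps\delta$.

  We have $2U_b=\int\psi(t-S)\,(\nabla_iV_b\cdot dq_i-\nabla_jV_b\cdot dq_j)$. An integration by parts therefore gives
  \begin{equation*}
    \D_1U_b=\sum_l\int_{S-1}^{S+1}k_l(t,x(t))\cdot\D_1q_l(t)\,dt
  \end{equation*}
  with smooth functions $k_l$. Consider the variation $\D_1x$ on $[t_m,T]$. Lemma~\ref{lem_shadow} and \eqref{eqn_yhat} show that, up to errors $\lesssim\eps\delta$, we have $\beta=0$ and
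  \begin{equation*}
    \zeta(t)=\hat\zeta(t_m)+(t-t_m)\,\hat\nu(t_m)\;.
  \end{equation*}
  Up to the same error, $\D_1U_b$ is thus a linear form in $\hat y(t_m)$ whose coefficients are regular functions. Here $\hat y(t_m)\lesssim\delta$, and $\D_2$ of the coefficients is $\lesssim\eps$. Moreover $\D_2\hat y(t_m)$ is negligible. Indeed, the coefficients and the source of the linear equation for $\hat y$ are smooth functions of the state, the collision data and $M$ before $t_m$, and all of these have negligible $\D_2$-derivatives. Hence $\Delta_2\D_1U_b\lesssim\eps\delta$, and we integrate in $s_1$.
\end{proof}

The second difference reduces the problem to an initial distribution that is a smooth function of the energies. There the Liouville theorem gives the answer, as in the Kawasaki formula of \cite{CELS}.

\begin{lemma}[Mean current]
  \label{lem_drift}
  $\EE[\Phi U_b]-\eps\,\EE\big[\Phi\,(\partial_ba_b)(h(t_0))\big]\lesssim\eps\,\delta^{1/4}$.
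\end{lemma}
\begin{proof}
  If $s_2=1$, the particles are uncoupled after $t_0+4L+1$, and $\mathcal F(s_1,1)\lesssim\eps^2$ by Lemma~\ref{lem_equi}. By Lemma~\ref{lem_second} we may therefore replace $\mathcal F(0,0)$ by $\mathcal F(1,0)$. Average over $w$ with a smooth mollifier at the scale $\delta$. Then apply Lemma~\ref{lem_equi} to the interval from $t_*+1$ to $t'=t_0+2L-1$. Up to an error $\lesssim\eps^2$ we obtain $\EE[\Phi\Gamma]$, where
  \begin{equation*}
    \Gamma=\int\varphi(E(t'))\,U_b\,dm(x(t'))\;.
  \end{equation*}
  Here $m$ is normalized to have mass one over each $E$. The probability density $\varphi$ depends on the speeds before the drive. It is supported within $C\delta$ of $h(t_0)$, and $\|\varphi\|_{C^k}\leq C\delta^{-N-k}$ for $k\leq2$.

  After $t'$ the protocol is Hamiltonian and preserves $m$. Since $j_b$ is odd in $p$, it follows that $\int\varphi(E(t))\,j_b(t)\,dm=0$ for all $t\geq t'$. Subtract this identity and expand $\varphi(E(t))$ at $E(t')$. Up to an error $\lesssim\eps^2\delta^{-2}$ we get
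  \begin{gather*}
    \Gamma=-\eps\sum_k\int\partial_{E_k}\varphi(E(t'))\,G_k\,dm\;,\\
    G_k=\int\psi(t-S)\,j_b(t)\int_{t'}^t\frac{\eps(t'')}{\eps}\,(p_k\cdot F_k)(t'')\,dt''\,dt\;.
  \end{gather*}
  Now regard $t'$ as the initial time and $\partial_{E_k}\varphi$ as the initial density. Keep the regular function $G_k$ fixed, and remove the coupling from the dynamics. By Lemma~\ref{lem_first} this changes $\Gamma$ by $\lesssim\eps^2\delta^{-N-2}=\eps\delta$. For the uncoupled flow $\langle G_k\rangle_E=a_b\,\partial_bE_k$ up to a negligible error, by \eqref{eqn_mixing} and Lemma~\ref{lem_GK}. So up to an error $\lesssim\eps\delta$
  \begin{equation*}
    \Gamma=-\eps\int a_b\,\partial_b\varphi\,dE=\eps\int\varphi\,\partial_ba_b\,dE\;.
  \end{equation*}
  The claim follows because $\partial_ba_b$ is locally Lipschitz.
\end{proof}

We collect the results of this section in the following estimate. In it the coefficients of $\cL$ are evaluated at $h$, and $\kappa=1/(5N+15)$.

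\begin{theorem}
  \label{thm_local}
  Let $f$ have bounded derivatives of orders one to three. For $6L\leq S\leq C\eps^{-2}$ and every $\Phi$ that is regular on $[0,t_0]$,
  \begin{equation*}
    \EE\Big[\Phi\int\psi(t-S)\,\frac{d}{dt}f(X(t))\,dt\Big]
    =\eps^2\,\EE\big[\Phi\,\cL f(X(t_0))\big]+O(\eps^{2+\kappa})\;.
  \end{equation*}
\end{theorem}
\begin{proof}
  By \eqref{eqn_slow} the integral equals, up to an error $\lesssim\eps^3$,
  \begin{equation*}
    \eps\sum_b\partial_bf(X(t_0))\,U_b
    +\eps^2\sum_{b,b'}\partial_b\partial_{b'}f(X(t_0))\int\psi(t-S)\,j_b(t)\int_{t_0}^tj_{b'}(t')\,dt'\,dt\;.
  \end{equation*}
  The derivatives of $f$ can be included in $\Phi$. By Lemma~\ref{lem_drift} the first sum contributes $\eps^2\sum\partial_ba_b\,\partial_bf$. In the second sum we end the coupling during $[t_0,t_0+1]$, which costs $\lesssim\eps^3$ by Lemma~\ref{lem_first}. We then split the inner integral at $t_0+3L$ and apply Lemma~\ref{lem_equi} to both parts. The earlier part is included in $\Phi$, and it contributes nothing because $\langle U_b\rangle_v=0$. By \eqref{eqn_mixing} and Lemma~\ref{lem_GK} the later part contributes $\eps^2\sum a_b\,\partial_b^2f$.
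\end{proof}

\section{Averaged dynamics}
\label{sect_avg}

The operator $\cL$ is the generator of the system
\begin{equation}
  \label{eqn_sde}
  \begin{split}
    d\bar Y_b&=(\partial_ba_b)(\bar E)\,dt+\sqrt{2a_b(\bar E)}\,dB_b\;,\qquad\bar Y_b(0)=0\;,\\
    d\bar E_k&=\sum_{b=(i,k)}d\bar Y_b-\sum_{b=(k,j)}d\bar Y_b\;,
  \end{split}
\end{equation}
with independent Brownian motions $B_b$. Since $a_b$ is non-negative and $C^2$, the coefficients are locally Lipschitz where all energies are positive. So there is a unique solution up to the first time at which an energy tends to zero. The process $\bar E$ stays on an open simplex $\Sigma$ of constant total energy.

\begin{lemma}[No particle comes to rest]
  \label{lem_rest}
  For almost every initial point in $\Sigma$, the solution of \eqref{eqn_sde} almost surely exists for all times. The uniform distribution on $\Sigma$ is reversible for $\bar E$.
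\end{lemma}
\begin{proof}
  For $r>0$ multiply all $a_b$ by a smooth function with values in $[0,1]$ that has compact support in $\Sigma$ and equals $1$ where $\min E_i\geq r$. The modified operator has $C^2$ diffusion coefficients and a Lipschitz drift. By \cite[Chapter~8, Theorem~2.5]{EK}, the smooth compactly supported functions form a core for it. It is symmetric on these functions, so the uniform distribution is reversible for the modified process.

  Start that process in equilibrium, and let $f=\sum_i\log\log(C/E_i)$ with a large $C$. By Lemma~\ref{lem_GK}(b)
  \begin{equation*}
    \int_\Sigma\sum_ba_b\,(\partial_bf)^2\leq C'\int_0^{C/2}\frac{dE}{E\log^2(C/E)}<\infty\;.
  \end{equation*}
  Following \cite{LZ}, apply It\^o's formula to the process and to its time reversal on $[0,\bar T]$, and subtract. The drifts cancel, so the increments of $f$ are expressed through two martingales. By Doob's inequality $\sup_{t\leq\bar T}|f(\bar E(t))-f(\bar E(0))|$ has a second moment that is bounded uniformly in $r$. Since $f\to\infty$ at $\partial\Sigma$, the probability of reaching $\min E_i\leq r$ before $\bar T$ tends to zero with $r$. Both claims follow.
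\end{proof}

We now return to the Hamiltonian flow without any restriction on the speeds.

\begin{theorem}[Averaged dynamics]
  \label{thm_main}
  Let the initial state have a fixed distribution that is absolutely continuous with respect to $m$. For every $\bar T>0$, the process
  \begin{equation*}
    \big(E(\eps^{-2}t),\,Y(\eps^{-2}t)\big)\;,\qquad0\leq t\leq\bar T\;,
  \end{equation*}
  converges in distribution, in the uniform topology, to the solution of \eqref{eqn_sde} with $\bar E(0)$ distributed as $E(0)$.
\end{theorem}
\begin{proof}
  By approximation in total variation we may assume that the density $\rho$ is smooth and compactly supported where all speeds are positive. Since $h-E=O(\eps)$, it suffices to consider $X$. Let
  \begin{equation*}
    \ell(X)=\min\{h_1,\dots,h_N,(1+|X|)^{-1}\}\;.
  \end{equation*}
  Fix a small $r_0>0$, and choose $r$ uniformly in $[r_0,2r_0]$, independently of the orbit. Let $\tau$ be the first $t\leq\bar T$ with $\ell(X(\eps^{-2}t))\leq r$, or $\bar T$ if there is none. Put $X^\eps(t)=X(\eps^{-2}(t\wedge\tau))$.

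  Averaged over $r$, the indicator of $\tau>\eps^2t_0$ is a Lipschitz function of the minimum of $\ell(X)$ on $[0,t_0]$. So it is regular, and it confines the speeds to a compact set. Let $t_1<t_2$, and let $\Phi$ be a bounded Lipschitz function of $X^\eps$ on $[0,t_1]$. Apply Theorem~\ref{thm_local} to the product of $\Phi$ with this indicator, and sum over the integers $S$ with $t_1\leq\eps^2t_0<t_2$. For smooth $f$ and $t_2-t_1\geq\eps^2$ we obtain
  \begin{equation}
    \label{eqn_martingale}
    \EE\Big[\Phi\Big(f(X^\eps(t_2))-f(X^\eps(t_1))-\int_{t_1\wedge\tau}^{t_2\wedge\tau}\cL f(X^\eps)\,dt+\mathcal R\Big)\Big]=O\big(\eps^\kappa(t_2-t_1)\big)\;.
  \end{equation}
  The remainder $\mathcal R=O(\eps L)$ comes from the two ends of the sum. They last a time $O(L)$, during which $X$ moves by $O(\eps L)$.

  By expanding the polynomial we may take $f=|X-X^\eps(t_1)|^k$ with $k=2$ or $4$. In this case Young's inequality gives $|\mathcal R|\leq\frac12f(X^\eps(t_2))+C(\eps L)^k$. Taking first $k=2$ and then $k=4$, we find
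  \begin{align*}
    \EE|X^\eps(t_2)-X^\eps(t_1)|^4&\leq C\big((t_2-t_1)^2+\eps^\kappa(t_2-t_1)+(\eps L)^4\big)\\
    &\leq C(t_2-t_1)^{1+\kappa/2}\;.
  \end{align*}
  For $t_2-t_1<\eps^2$ the last bound follows directly from \eqref{eqn_slow}. Hence the pairs $(X^\eps,\tau)$ are tight.

  In any limit point, \eqref{eqn_martingale} holds with no remainder and with zero on the right. Also, $\ell$ reaches the level $3r_0$ before $\tau$ unless $\tau=\bar T$. By optional stopping, the limit solves the martingale problem for $\cL$ until $\ell$ reaches $3r_0$. Up to that time it therefore has the law of the solution of \eqref{eqn_sde}. By Lemma~\ref{lem_rest}, the probability of reaching this level before $\bar T$ tends to zero with $r_0$.
\end{proof}

Theorem~\ref{thm_main} concerns times of order $\eps^{-2}$. Because the flow preserves $m$, it also has a consequence for infinite times. For a bounded continuous function $g$ of $(q,p)$, let $g^*_\eps$ be its time average over $[0,\infty)$ under the flow of $H_\eps$. Let $\bar g(\mathcal E)$ be its average with respect to uniform positions and momenta uniform on the sphere $|p|^2=2\mathcal E$, and put $\bar g(\mathcal E)=\bar g(0)$ for $\mathcal E<0$.

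\begin{theorem}[Asymptotic ergodicity]
  \label{thm_ergodic}
  Suppose that the active bonds connect all particles. If $N=2$, suppose in addition that $a_b>0$. Then $\bar E$ is ergodic on each simplex $\Sigma$. Furthermore $g^*_\eps\to\bar g(H_0)$ in probability as $\eps\to0$, for every absolutely continuous initial distribution.
\end{theorem}
\begin{proof}
  Let $A\subset\Sigma$ be an invariant set. The restriction of the uniform measure to $A$ is reversible. So for $f_1,f_2\in C^\infty_c(\Sigma)$ we have $\int_Af_1\cL f_2=\int_Af_2\cL f_1$ and $\int_A\cL(f_1f_2)=0$. Together these give
  \begin{equation*}
    \int_A\sum_b\partial_b\,(f_1\,a_b\,\partial_bf_2)=0\;.
  \end{equation*}
  Take $f_2$ linear near the support of $f_1$. Then, as a distribution, $1_A$ is annihilated by $C^2$ vector fields that span, at each point, the same space as the $\partial_b$ with $a_b>0$.

  By Lemma~\ref{lem_GK}(c) and connectedness, this is the whole tangent space outside finitely many hyperplanes $E_i=rE_j$, where $(i,j)$ is active. So $1_A$ is constant between these hyperplanes. If $N\geq3$, then another active bond contains exactly one of $i$ and $j$. Its direction is transversal to the hyperplane $E_i=rE_j$, and its coefficient is positive at a generic point of that hyperplane. Hence $1_A$ does not jump there, and $\bar E$ is ergodic.

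  Let $\mu_\eps$ be the invariant probability measure proportional to $e^{-H_\eps}m$. It converges in total variation to $\mu_0$, which is equivalent to $m$. Put $\hat g=\langle g\rangle_E$, and let $\mathcal A_t$ denote the time average over $[0,t]$. By invariance, in the norm of $L^1(\mu_\eps)$,
  \begin{equation*}
    \|g^*_\eps-\bar g(H_\eps)\|\leq\|\mathcal A_t(g-\hat g)\|+\|\mathcal A_{t/\eps^2}\,\hat g-\bar g(H_\eps)\|\;.
  \end{equation*}
  Let $\eps\to0$ with $t$ fixed. The first term converges to its value for the uncoupled flow, because non-singular orbits depend continuously on $\eps$. By Theorem~\ref{thm_main} the second converges to the corresponding expression for $\bar E$. Both limits tend to zero as $t\to\infty$, the first by \eqref{eqn_mixing} and the second by the ergodicity of $\bar E$. Here we use that uniform momenta on the sphere give uniform energies on $\Sigma$.
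\end{proof}

Finally, consider a ring of $N\geq3$ identical cells with bonds $(i,i+1)$, all carrying the same potential and hence the same coefficient $a$. Start it from the Gibbs distribution at temperature $\vartheta$. This converges in total variation as $\eps\to0$, so Theorem~\ref{thm_main} applies. The limit $\bar E$ is stationary, and at each time the energies are independent exponential variables with mean $\vartheta$. Let $\mathcal Y=\sum_b\bar Y_b$ be the total heat transported along the ring. The Green--Kubo conductivity is the large time value of $\EE\,\mathcal Y(t)^2/(2Nt\vartheta^2)$. We assume that
\begin{equation}
  \label{eqn_nondeg}
  a(E,E')\geq C^{-1}\min(E,E')\,(E+E')^{-1/2}\;.
\end{equation}
By \eqref{eqn_spectral} this holds, for example, for $V(q,q')=f_1(q)f_2(q')$ whenever $f_1$ and $f_2$ have positive asymptotic variance for the billiard flow.

\begin{theorem}[Normal conductivity]
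  \label{thm_cond}
  Under \eqref{eqn_nondeg} there is a constant $C$ such that for all $N\geq3$, $t>0$ and $\vartheta>0$
  \begin{equation*}
    C^{-1}\vartheta^{-3/2}\leq\frac{\EE\,\mathcal Y(t)^2}{2Nt\vartheta^2}\leq C\,\vartheta^{-3/2}\;.
  \end{equation*}
\end{theorem}
\begin{proof}
  The Hamiltonian flow is reversible. So reversing time on $[0,t]$ preserves the law of the limit and changes the signs of the increments of $\bar Y$. Write $\mathcal Y(t)=\mathcal M+\mathcal S$, where $\mathcal S=\int_0^t\sum\partial_ba_b\,dt'$ and $\mathcal M$ is the martingale part. Under the reversal $\mathcal Y(t)$ is odd and $\mathcal S$ is even. Thus $\mathcal Y(t)$ is the odd part of $\mathcal M$, and
  \begin{equation*}
    \EE\,\mathcal Y(t)^2\leq\EE\mathcal M^2=2Nt\,\EE a\;.
  \end{equation*}

  For the lower bound let $u_b=E_iE_{i+1}$, and consider the Stratonovich integral
  \begin{equation*}
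    \mathcal N=\sum_b\int_0^t\frac{u_b}{a_b}\circ d\bar Y_b\;,
  \end{equation*}
  which is odd under the reversal. Its drift is $\sum_b\partial_bu_b=\sum_i(E_i-E_{i+1})=0$, so it is a martingale. Therefore
  \begin{equation*}
    \EE[\mathcal N\mathcal Y(t)]=\EE[\mathcal N\mathcal M]=2Nt\,\EE u_b\;,\qquad
    \EE\mathcal N^2=2Nt\,\EE[u_b^2/a_b]\;,
  \end{equation*}
  and the last expectation is finite by \eqref{eqn_nondeg}. The Cauchy--Schwarz inequality gives $\EE\,\mathcal Y(t)^2\geq2Nt\,(\EE u_b)^2/\EE[u_b^2/a_b]$. By homogeneity both bounds are constant multiples of $Nt\sqrt\vartheta$.
\end{proof}

\section{Conclusion}

For inelastic collisions \cite{Gr} the average of the slow motion does not vanish, and it yields a differential equation. For a Hamiltonian interaction that average is zero. The transport is then carried by fluctuations, and its coefficients are given by Green--Kubo integrals. Theorem~\ref{thm_main} completes the first step of the program of \cite{GG} for smoothly coupled planar billiards. Theorem~\ref{thm_ergodic} shows that a possible failure of ergodicity at fixed $\eps$ becomes invisible to continuous observables as $\eps\to0$.

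We have not derived Fourier's law. The number of particles is fixed while $\eps\to0$, and Theorem~\ref{thm_cond} concerns the limiting process. A heat equation would require a hydrodynamic limit for \eqref{eqn_sde}, whose coefficients degenerate at small energies.

Apart from the finite horizon, the proof needs the speeds to stay away from zero, since otherwise the cone field of Section~\ref{sect_cones} is lost. Here this is guaranteed by Lemma~\ref{lem_rest}. The thermostatted particles of \cite{BCKL1} are expected to reach zero speed in the limit, so a complete treatment of that model requires an additional idea.

\end{document}
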